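\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\veps}{\varepsilon}
\newcommand{\Sb}{\mathcal S^{\beta}(R)}
\newcommand{\K}{\mathcal K}
\newcommand{\Id}{\mathrm{Id}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem{de}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{xmpl}{Example}

\title{Minimax rates for the non-Abelian X-ray transform\\
via truncated Gaussian priors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-Abelian X-ray transform maps a matrix field on a surface to its
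path-ordered exponentials along geodesics. Bayesian recovery of the field from
$n$ noisy samples is known to be consistent, but the optimal rate has remained
open. We show that on every simple surface, and for every Sobolev smoothness
$\beta>1$, the minimax rate in $L^2$ is $n^{-\beta/(2\beta+3)}$, and that
truncated Gaussian priors attain it. The fields need not be skew-Hermitian or
vanish near the boundary. We pass from the direct to the inverse problem through
the modulus of continuity, as Agapiou and Math\'e did for linear problems. The
link condition needed for this is proved here: the transform is bi-Lipschitz from
$H^{-1/2}$ to $L^2$ on each compact set of continuous fields. In particular, it
is injective on continuous fields.
\end{abstract}

\section{Outline}\label{sec:outline}

We consider the recovery of an \emph{unknown matrix field}
$\Phi\colon M\to\C^{m\times m}$ on a compact Riemannian surface $M$ with
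boundary. Let $\gamma_z\colon[0,\tau(z)]\to M$ be the geodesic which enters $M$
with position and direction $z$. Along it we solve
\begin{equation}\label{eq:ode}
 \dot U_\Phi(t)=U_\Phi(t)\,\Phi(\gamma_z(t)),\qquad U_\Phi(0)=\Id .
\end{equation}
The function $C_\Phi(z):=U_\Phi(\tau(z))$ is the \emph{non-Abelian X-ray
transform} of $\Phi$. The \emph{observations} $D_n=(Z_i,Y_i)_{i\le n}$ are
\begin{equation}\label{eq:model}
 Y_i=C_\Phi(Z_i)+\xi_i,\qquad i=1,\dots,n.
\end{equation}
Here the $Z_i$ are drawn from a design distribution $\nu$, the $\xi_i$ are
standard Gaussian in the real Euclidean space $\C^{m\times m}$, and all these
variables are independent. The model describes polarimetric neutron
tomography~\cite{Sales}, and it is one of the principal examples in the theory of
non-linear Bayesian inverse problems~\cite{Nickl}.

Uniqueness in the Euclidean plane goes back to~\cite{Novikov,Eskin}. On simple
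surfaces it was proved for smooth skew-Hermitian fields in~\cite{PSU12}, and for
all smooth fields in~\cite{PS}. The asymptotically hyperbolic setting is studied
in~\cite{EG}.

The statistical analysis of~\eqref{eq:model} began with Monard, Nickl and
Paternain~\cite{MNP}. For skew-Hermitian $C^1$ fields they bound the $L^2$
distance of two fields by the $H^1$ distance of their transforms. They combine
this with the rate $n^{-\beta/(2\beta+2)}$ for estimating $C_\Phi$, where $\beta$
is the smoothness of $\Phi$, and they obtain an algebraic rate for $\Phi$. Its
exponent is below $(\beta-1)/(2\beta+2)$. Later work gave Bernstein--von Mises
theorems for smooth functionals~\cite{MNP2}, and H\"older stability and
consistency in higher dimensions~\cite{Bohr}. Closest to the present study
is~\cite{BN}, where estimates of order one half are proved for the linearized
transform on the Euclidean disc and are used to analyze sampling algorithms. To
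our knowledge the minimax rate for~\eqref{eq:model} has not been determined, and
no posterior has been shown to attain it. We settle both questions.

We follow the method of Agapiou and Math\'e~\cite{AM}, which builds
on~\cite{KS}. For a linear problem with a truncated Gaussian prior, they first
derive a contraction rate for the \emph{direct} problem. They then bound the
\emph{modulus of continuity} of the inverse on the truncation space by Jackson
and Bernstein inequalities. Their key observation is that one truncation level is
optimal for both steps, so that nothing is lost in combining them. This rests on
a two-sided \emph{link condition} between the forward operator and the prior
covariance, which is an assumption in~\cite{AM}.

For the non-linear map $\Phi\mapsto C_\Phi$ the corresponding condition reads
\begin{equation}\label{eq:link-intro}
 \norm{C_\Phi-C_\Psi}{L^2}\asymp\norm{\Phi-\Psi}{H^{-1/2}},
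\end{equation}
and most of our work goes into proving it. When $\beta$ is close to one, the
priors control little more than a H\"older norm of small order. We therefore
need~\eqref{eq:link-intro} for fields to which the uniqueness theorems on simple
surfaces do not apply, and we prove it for continuous fields.

Section~\ref{sec:setting} contains the setting and the main result,
Theorem~\ref{thm:main}. The link condition is Theorem~\ref{thm:link} in
Section~\ref{sec:link}, which can be read without the statistical parts. The
direct problem is treated in Section~\ref{sec:direct}, and the modulus of
continuity in Section~\ref{sec:modulus}. Examples follow in
Section~\ref{sec:examples}. All proofs are collected in
Section~\ref{sec:proofs}.

\section{Setting and main result}\label{sec:setting}

\subsection{Notation}

For $t\ge0$ we write $\norm{\cdot}{t}$ for the norm of the Sobolev space
$H^t(M)$, with no boundary conditions. The dual space is $H^{-t}_M$, with norm
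$\norm{\cdot}{-t}$. It consists of the $H^{-t}$ distributions on a larger surface
which are supported in $M$, and it contains $L^2(M)$ as a dense subspace. The
norm of $L^2(\nu)$ is $\norm{\cdot}{\nu}$, and likewise for other measures. We
write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if also
$b\lesssim a$. Constants never depend on $n$.

\subsection{Geometry and design}

Throughout, $M$ is a smooth \emph{simple} surface. This means that $M$ is
connected, its boundary is strictly convex, every geodesic reaches the boundary,
and there are no conjugate points. Such a surface is diffeomorphic to a disc. We
refer to~\cite{PSU} for the geometric background.

Let $SM$ be the unit tangent bundle. For $z=(x,v)\in SM$ with $x\in\partial M$,
let $\vartheta(z)$ be the inner product of $v$ with the inward unit normal.
Geodesics are parametrized by $\partial_+SM=\{\vartheta\ge0\}$. This set carries
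the \emph{fan-beam measure} $\lambda$, the product of arc length and angle, and
the \emph{Santal\'o measure} $\mu=\vartheta\lambda$.

\begin{ass}[design]\label{ass:design}
The probability measure $\nu$ on $\partial_+SM$ satisfies
$\mu\lesssim\nu\lesssim\lambda$.
\end{ass}

\subsection{Smoothness and prior distribution}

We fix a real linear subspace $\g\ne\{0\}$ of $\C^{m\times m}$, a smoothness
$\beta>1$ and a radius $R>0$. The true field $\Phi_0$ belongs to
\[
 \Sb:=\{\Phi\in H^\beta(M,\g),\ \norm{\Phi}{\beta}\le R\}.
\]
Here $\norm{\cdot}{\beta}$ may be any Hilbert norm which generates the topology.
We also fix $0<\alpha<\min\{1,\beta-1\}$, so that $\Sb$ is bounded in the
H\"older space $C^\alpha(M)$.

Let $e_1,e_2,\dots$ be an orthonormal basis of $L^2(M,\g)$ which is orthogonal in
$H^\beta$, ordered so that $\sigma_j:=1/\norm{e_j}{\beta}$ is non-increasing. The
$\sigma_j$ are the singular numbers of a Sobolev embedding in two dimensions, and
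hence $\sigma_j\asymp j^{-\beta/2}$. Interpolation and duality give
$\norm{h}{t}^2\asymp\sum_j j^t\scalar{h}{e_j}^2$ for $|t|\le\beta$. The
projections $P_k$ onto $X_k:=\operatorname{span}\{e_1,\dots,e_k\}$ therefore obey
the Jackson and Bernstein inequalities
\begin{equation}\label{eq:JB}
 \norm{h-P_kh}{t}\lesssim k^{(t-t')/2}\norm{h}{t'},\qquad
 \norm{P_kh}{t'}\lesssim k^{(t'-t)/2}\norm{h}{t},
\end{equation}
for $-\beta\le t\le t'\le\beta$. We put $X_\infty=H^\beta$ and $P_\infty=\Id$,
and we set
\begin{equation}\label{eq:kn}
 k_n:=\lceil n^{2/(2\beta+3)}\rceil,\qquad
 \delta_n:=k_n^{-\beta/2-1/4},\qquad \veps_n:=k_n^{-\beta/2}.
\end{equation}
Then $n\delta_n^2\asymp k_n$ and $\veps_n\asymp n^{-\beta/(2\beta+3)}$.

\begin{de}[truncated prior]
Given $K_n\in\mathbb N\cup\{\infty\}$, the prior $\Pi_n$ is the law of
\[
 k_n^{-1/2}\sum_{j\le K_n}\sigma_jg_je_j,
\]
where the $g_j$ are independent standard Gaussian variables.
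\end{de}

If $\norm{\cdot}{\beta}$ is the Cameron--Martin norm of a Whittle--Mat\'ern field,
then this is its truncated and rescaled Karhunen--Lo\`eve series. The use of a
shrinking factor to control the non-linearity is due to~\cite{MNP}.

\begin{ass}[truncation]\label{ass:trunc}
Either $\nu\lesssim\mu$ and $K_n\ge k_n$, or $K_n\ge k_n^{1+1/(2\beta)}$.
\end{ass}

\subsection{Main result}

We write $\Pi_n(\cdot\,|D_n)$ for the posterior, and $\PP_0$, $\E_0$ for
probability and expectation when the data are generated by $\Phi_0$.

\begin{thm}\label{thm:main}
Let $M$ be a simple surface, let $\beta>1$, and suppose that
Assumption~\ref{ass:design} holds.
\begin{enumerate}
\item Under Assumption~\ref{ass:trunc} there is a constant $C$ such that
\[
 \sup_{\Phi_0\in\Sb}\PP_0\Big(\int\norm{\Phi-\Phi_0}{0}^2\,d\Pi_n(\Phi|D_n)
 >C\veps_n^2\Big)\le Ce^{-k_n/2}.
\]
Hence the posterior contracts at the rate $\veps_n$, and the posterior mean
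converges at this rate.
\item With the infimum taken over all estimators,
\[
 \inf_{\hat\Phi}\sup_{\Phi_0\in\Sb}\E_0\norm{\hat\Phi-\Phi_0}{0}^2
 \asymp n^{-2\beta/(2\beta+3)},\qquad n\to\infty.
\]
\end{enumerate}
\end{thm}

The condition $\beta>1$ is exactly the one under which all fields in $\Sb$ are
continuous. The prior depends on $\beta$ but not on $R$. We do not treat
adaptation to $\beta$.

\section{A link condition for the non-Abelian X-ray transform}\label{sec:link}

By~\eqref{eq:ode}, the derivative of $U_\Phi U_\Psi^{-1}$ is
$U_\Phi(\Phi-\Psi)U_\Psi^{-1}$. Integration gives the well-known
pseudo-linearization formula, see~\cite{MNP},
\begin{equation}\label{eq:pseudo}
 C_\Phi C_\Psi^{-1}-\Id=L_{\Phi,\Psi}(\Phi-\Psi),\qquad
 L_{\Phi,\Psi}h(z):=\int_0^{\tau(z)}U_\Phi(t)\,h(\gamma_z(t))\,U_\Psi(t)^{-1}dt.
\end{equation}

\begin{thm}\label{thm:link}
Let $M$ be a simple surface, and let $\mathcal C$ be a compact subset of
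$C(M,\C^{m\times m})$. Uniformly over $\Phi,\Psi\in\mathcal C$ and
$h\in L^2(M,\C^{m\times m})$ we have
\[
 \norm{L_{\Phi,\Psi}h}{\mu}\asymp\norm{h}{-1/2}
 \qquad\text{and}\qquad
 \norm{C_\Phi-C_\Psi}{\mu}\asymp\norm{\Phi-\Psi}{-1/2}.
\]
In particular, $\Phi\mapsto C_\Phi$ is injective on $C(M,\C^{m\times m})$.
\end{thm}

We first obtain the lower bound up to a compact term, and then remove that term.

\subsection{Stability up to a compact term}

Attaching thin collars to $M$ gives simple surfaces $M_1$ and $M_2$, with $M$ in
the interior of $M_1$ and $M_1$ in the interior of $M_2$, such that a geodesic
which leaves $M$ does not return. In this section and its proofs we work on
$M_1$, and $\tau$ and $\mu$ refer to $M_1$ unless stated otherwise. Let
$\varphi_t$ be the geodesic flow and $X$ its generator. An orthonormal frame
provides an angle $\theta$ on the fibres of $SM_1$, and we put
$V=\partial_\theta$.

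For $F\in L^2(SM_1)$ and $z\in\partial_+SM_1$ we define the complete and the
incomplete integral along the flow by
\[
 IF(z):=\int_0^{\tau(z)}F(\varphi_tz)\,dt,\qquad
 JF(\varphi_tz):=\int_0^tF(\varphi_{t'}z)\,dt'.
\]
Given a continuous field $\Xi\colon M_1\to\C^{r\times r}$, let $W_\Xi$ solve
$XW_\Xi=W_\Xi\,\Xi$ with $W_\Xi=\Id$ on $\partial_+SM_1$. A \emph{pair}
$f=(f_0,f_{-1})$ of $\C^r$-valued functions or distributions on $M_1$ is
identified with $f_0+e^{-i\theta}f_{-1}$ on $SM_1$. We set
\[
 I_\Xi f:=I(W_\Xi f),\qquad J_\Xi f:=W_\Xi^{-1}J(W_\Xi f).
\]
Theorem~\ref{thm:link} concerns only pairs $(h,0)$, but its proof needs general
ones.

\begin{prop}\label{prop:fredholm}
For each $b>0$ there is a constant $C_b$ with the following property. If
$\Xi,\Xi'$ are continuous and bounded by $b$, then $I_\Xi$ and $J_\Xi$ extend
continuously to pairs $f$ in $H_M^{-1/2}$, and
\begin{align}
 \norm{I_\Xi f}{\mu}+\norm{J_\Xi f}{L^2(SM_1)}&\le C_b\norm{f}{-1/2},
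 \label{eq:upper}\\
 \norm{I_\Xi f-I_{\Xi'}f}{\mu}&\le C_b\norm{\Xi-\Xi'}{\infty}\norm{f}{-1/2},
 \label{eq:perturb}\\
 \norm{f}{-1/2}&\le C_b\norm{I_\Xi f}{\mu}+C(\Xi)\norm{f}{-1},
 \label{eq:fredholm}
\end{align}
where the constant $C(\Xi)$ may depend on $\Xi$.
\end{prop}

\subsection{Removing the compact term}

A function or distribution $u$ on $SM_1$ has a Fourier expansion
$u=\sum_{j\in\mathbb Z}u_j$ in the angle, with $Vu_j=iju_j$. We call $u_j$ the
$j$-th \emph{mode}, and we put $Qu:=\sum_{j\ge0}u_j$. As usual, $u$ is called
(fibrewise) \emph{holomorphic} if $Qu=u$. Consider the space
\[
 \K_\Xi:=\big\{u\in L^2(SM_1,\C^r),\ \operatorname{supp}u\subset SM,\ Qu=u,\
 (X+\Xi)u\text{ has no positive modes}\big\}.
\]
The following three results show that this space is trivial. In each of them
$\Xi$ is continuous.

\begin{lem}\label{lem:finite}
The space $\K_\Xi$ is finite dimensional.
\end{lem}

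\begin{lem}\label{lem:eigen}
If $\K_\Xi\ne\{0\}$, then there are $0\ne u\in\K_\Xi$ and a holomorphic scalar
function $p\in C^\infty(SM_1)$ without zeros such that $Q(\bar pu)=0$.
\end{lem}

\begin{lem}\label{lem:carleman}
Let $p\in C^\infty(SM_1)$ be holomorphic and without zeros. If $u\in\K_\Xi$ and
$Q(\bar pu)=0$, then $u=0$.
\end{lem}

\begin{prop}\label{prop:injective}
Let $\Xi$ be continuous and let $h\in H^{-1/2}_M$. If $I_\Xi h=0$, then $h=0$.
\end{prop}

\subsection{Interlude}

For weights with enough derivatives it is standard that ellipticity of the normal
operator and injectivity together imply stability, see~\cite{FSU}. Sharp bounds
for the unweighted transform are given in~\cite{AS}. The point of
Proposition~\ref{prop:fredholm} is that only the derivative of the weight along
the flow is needed. For $W_\Xi$ this derivative is controlled by
$\norm{\Xi}{\infty}$.

The known proofs of injectivity use more regularity. The energy identity
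in~\cite{PSU12,MNP} contains the derivative of the field, and~\cite{PS} reduces
general smooth fields to the unitary case by a loop group factorization. Our
argument uses instead that holomorphic first integrals of the flow act on the
finite dimensional space $\K_\Xi$. On each fibre, an eigenvector of this action
lies in a fixed finite dimensional space of smooth functions, and so it obeys a
Bernstein inequality in $\theta$. With that inequality a bounded field can be
absorbed in the energy estimate.

Two ideas here are borrowed. Letting holomorphic functions act on a finite
dimensional obstruction space is familiar from complex analysis,
see~\cite{Laufer}, and see~\cite{BP} for the complex geometry behind transport
equations. The twisting by a scalar connection of large curvature in
Lemma~\ref{lem:carleman} is the device of~\cite{PSU12}.

\section{The direct problem under truncated Gaussian priors}\label{sec:direct}

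\subsection{Geodesics close to the boundary}

Theorem~\ref{thm:link} is stated for the measure $\mu$. The fan-beam measure
$\lambda$ gives more weight to geodesics which are nearly tangent to the
boundary, so it requires a stronger norm on the fields. By strict convexity there
is a constant $c_0$ such that $\gamma_z$ stays within distance
$c_0\vartheta(z)^2$ of $\partial M$. Let $\chi_i$ be the indicator of the collar
$\{x\in M,\ \operatorname{dist}(x,\partial M)\le c_04^{-i}\}$. We fix $i_0$ such
that boundary normal coordinates are valid on these collars for $i\ge i_0$, and
we define the Hilbert norm
\[
 \norm{h}{*}^2:=\norm{h}{-1/2}^2+\sum_{i\ge i_0}2^i\norm{\chi_ih}{-1/2}^2 .
\]

\begin{lem}\label{lem:boundary}
\begin{enumerate}
\item Uniformly over $\Phi,\Psi$ in a compact subset of $C(M,\g)$,
\[
 \norm{C_\Phi-C_\Psi}{\lambda}\lesssim
 \min\{\norm{\Phi-\Psi}{*},\norm{\Phi-\Psi}{0}\}.
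\]
\item We have $\norm{h}{*}\lesssim\norm{h}{\infty}$. The singular numbers of the
identity map from $\norm{\cdot}{\beta}$ to $\norm{\cdot}{*}$ satisfy
$s_j\lesssim j^{-\beta/2-1/4}$.
\end{enumerate}
\end{lem}

These singular numbers decay as fast as those for $\norm{\cdot}{-1/2}$, so the
boundary terms do not change the rate. They enter only through the truncation
bias, which accounts for the second alternative in Assumption~\ref{ass:trunc}.

\subsection{Contraction rate}

As in~\cite[App.~A]{AM} and~\cite{KS}, we allow a small remainder outside the
space $X_k$. To control the non-linearity we add a H\"older bound, and we let
\[
 S(k,L):=\big\{\Phi\in C^\alpha(M,\g),\ \norm{\Phi}{C^\alpha}\le L,\
 \norm{\Phi-P_k\Phi}{0}\le Lk^{-\beta/2}\big\}.
\]

\begin{thm}\label{thm:direct}
Under Assumptions~\ref{ass:design} and~\ref{ass:trunc} there are constants $L,C$
such that the following holds for all $\Phi_0\in\Sb$. Let
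\[
 \mathcal A_n:=\{\Phi\in S(k_n,L),\
 \norm{C_\Phi-C_{\Phi_0}}{\nu}\le L\delta_n\}.
\]
With $\PP_0$-probability at least $1-Ce^{-k_n/2}$ we have
\[
 \int_{\mathcal A_n^c}\big(1+\norm{\Phi}{0}^2\big)\,d\Pi_n(\Phi|D_n)
 \le e^{-k_n/2}.
\]
\end{thm}

The posterior is not Gaussian, so the explicit calculations of~\cite{AM} are not
available. We combine Lemma~\ref{lem:boundary} with the testing method for
Gaussian priors~\cite{vVvZ,MNP}.

\section{Modulus of continuity and the inverse problem}\label{sec:modulus}

For a set $S$ of fields, the modulus of continuity at $\Phi_0$ is
\[
 \omega_{\Phi_0}(S,\delta):=\sup\{\norm{\Phi-\Phi_0}{0},\ \Phi\in S,\
 \norm{C_\Phi-C_{\Phi_0}}{\nu}\le\delta\}.
\]

\begin{prop}\label{prop:modulus}
Let Assumption~\ref{ass:design} hold and let $L>0$. Uniformly over
$\Phi_0\in\Sb$, $k\in\mathbb N$ and $\delta>0$ we have
\[
 \omega_{\Phi_0}(S(k,L),\delta)\lesssim k^{-\beta/2}+k^{1/4}\delta .
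\]
\end{prop}

In the direct problem, the level $k_n$ balances the squared bias
$k^{-\beta-1/2}$ against the variance $k/n$. For $\delta=\delta_n$ the same level
balances the two terms in Proposition~\ref{prop:modulus}, and both equal
$\veps_n$. Thus the agreement of the truncation levels found in~\cite{AM}
persists in this non-linear problem, and it yields the upper bounds in
Theorem~\ref{thm:main}. Neither of the two rates can be improved.

\begin{prop}\label{prop:lower}
Under Assumption~\ref{ass:design} we have, for large $n$,
\[
 \inf_{\hat\Phi}\sup_{\Phi_0\in\Sb}\E_0\norm{\hat\Phi-\Phi_0}{0}^2
 \gtrsim\veps_n^2,\qquad
 \inf_{\hat C}\sup_{\Phi_0\in\Sb}\E_0\norm{\hat C-C_{\Phi_0}}{\nu}^2
 \gtrsim\delta_n^2 .
\]
\end{prop}

\begin{rem}
Optimizing over $k$ in Proposition~\ref{prop:modulus} gives the conditional
stability estimate
$\norm{\Phi-\Psi}{0}\lesssim\norm{C_\Phi-C_\Psi}{\mu}^{2\beta/(2\beta+1)}$ on
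$\Sb$. The constant comes from a compactness argument and, unlike the one
in~\cite{MNP}, it is not explicit.
\end{rem}

\section{Examples}\label{sec:examples}

\begin{xmpl}[fan-beam design]
Let $\g=\mathfrak{so}(m)$ and $\nu\propto\lambda$. The imaginary parts of the
data are then pure noise, and~\eqref{eq:model} is the model of~\cite{MNP}.
Theorem~\ref{thm:main} allows $K_n=\infty$. It therefore covers the
Whittle--Mat\'ern prior used there, once the scaling factor $n^{-1/(2\beta+2)}$
is replaced by $k_n^{-1/2}\asymp n^{-1/(2\beta+3)}$. For $\beta=4$ the minimax
exponent is $4/11$, whereas the earlier exponent is below $3/10$.
\end{xmpl}

\begin{xmpl}[parallel-beam design]
Let $M$ be the Euclidean disc, and draw lines with uniform direction and uniform
offset. Then $\nu\propto\mu$, and we may take $K_n=k_n$. A Gaussian prior on a
space of dimension $\lceil n^{2/(2\beta+3)}\rceil$ is thus optimal for the direct
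and the inverse problem at once.
\end{xmpl}

\begin{xmpl}[media with absorption]
For $\g=\C^{m\times m}$ the data no longer lie in a compact group. The minimax
rate is still $n^{-\beta/(2\beta+3)}$, which is the classical rate for the linear
Radon transform in the plane.
\end{xmpl}

\section{Proofs}\label{sec:proofs}

We use the following known facts. They hold on every simple surface, and we state
them for $M$.

\begin{enumerate}
\item[(F1)] In the coordinates $(z,t)\mapsto\varphi_tz$ the volume of $SM$ is
$d\mu(z)\,dt$ (Santal\'o's formula). Moreover, $\tau\lesssim\vartheta$ on
$\partial_+SM$. See~\cite[Ch.~3]{PSU}.

\item[(F2)] We have $X=\eta_++\eta_-$, where the complex vector fields $\eta_\pm$
shift modes by $\pm1$. They satisfy $\eta_+^*=-\eta_-$ and
$[\eta_+,\eta_-]=\frac i2\kappa V$, with $\kappa$ the Gaussian curvature. A real
one-form $A$, viewed as a function on $SM$, equals $A_1+A_{-1}$ with
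$\overline{A_1}=A_{-1}$, and $i(\eta_+A_{-1}-\eta_-A_1)$ is a fixed non-zero real
multiple of $\star dA$. See~\cite{GK} and~\cite[Ch.~6]{PSU}.

\item[(F3)] If $a\in C^\infty(SM)$ has only the modes $-1,0,1$, then $Xw=a$ has a
holomorphic solution $w\in C^\infty(SM)$. See~\cite{SU,PSU13}
and~\cite[Ch.~10]{PSU}.

\item[(F4)] Let $G(x,v,t)$ be matrix valued, and smooth for $x$ in the interior
and $0\le t<\tau(x,v)$, where $\tau(x,v)$ is the exit time. Then
\[
 N_Gf(x):=\int_{S_xM}\int_0^{\tau(x,v)}G(x,v,t)f(\exp_xtv)\,dt\,dv
\]
is a classical pseudodifferential operator of order $-1$ in the interior. (Its
kernel is $1/\operatorname{dist}(x,y)$ times a smooth function of polar
coordinates.) If $G(x,v,t)=W(x,v)^*W(\varphi_t(x,v))$, then $N_G+N_G^*$ has the
principal symbol
\[
 2\pi|\zeta|^{-1}\sum_{v\in S_xM,\ \zeta(v)=0}W(x,v)^*W(x,v),
 \qquad 0\ne\zeta\in T^*_xM.
\]
See~\cite[Ch.~VI]{Stein}, \cite[Ch.~8]{PSU} and~\cite{FSU}.
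\end{enumerate}

\subsection{Proofs of Section~\ref{sec:link}}

\begin{proof}[Proof of Proposition~\ref{prop:fredholm}]
By density it suffices to consider pairs $f$ in $L^2(M)$.

\emph{Smooth weights.} Expanding the squares and using (F1), we find for
$F\in L^2(SM_1)$ that
\begin{align*}
 \norm{IF}{\mu}^2&=2\operatorname{Re}\int_{SM_1}\int_0^{\tau(x,v)}
 F(x,v)^*F(\varphi_t(x,v))\,dt,\\
 \norm{JF}{L^2}^2&=2\operatorname{Re}\int_{SM_1}\int_0^{\tau(x,v)}
 (\tau(x,v)-t)\,F(x,v)^*F(\varphi_t(x,v))\,dt .
\end{align*}
The exit time is smooth over the interior of $M_1$. For
$F=f_0+e^{-i\theta}f_{-1}$ both expressions therefore have the form
$2\operatorname{Re}\scalar{N_Gf}{f}$, and (F4) gives
\begin{equation}\label{eq:flat}
 \norm{If}{\mu}+\norm{Jf}{L^2}\lesssim\norm{f}{-1/2}.
\end{equation}
The same bound holds for pairs supported in any fixed compact subset of the
interior of $M_1$.

Now let $\Xi'$ be smooth and bounded by $b$. Then $W_{\Xi'}$ is smooth over the
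interior, and $\norm{I_{\Xi'}f}{\mu}^2=\scalar{\mathcal N_{\Xi'}f}{f}$ for an
operator $\mathcal N_{\Xi'}$ of order $-1$. The two directions with $\zeta(v)=0$
have angles $\theta$ and $\theta+\pi$, and
\[
 |f_0+e^{-i\theta}f_{-1}|^2+|f_0-e^{-i\theta}f_{-1}|^2
 =2|f_0|^2+2|f_{-1}|^2 .
\]
Hence the principal symbol of $\mathcal N_0$ is $4\pi|\zeta|^{-1}\Id$. By
Gronwall's inequality $W_{\Xi'}^{-1}$ is bounded in terms of $b$. So the
principal symbol of $\mathcal N_{\Xi'}$ is at least $2c_b$ times that of
$\mathcal N_0$, where $c_b>0$ depends only on $b$. We apply G\aa rding's
inequality to $\mathcal N_{\Xi'}-c_b\mathcal N_0$ and to $\mathcal N_0$, and
obtain
\begin{equation}\label{eq:garding}
 \norm{f}{-1/2}\le C_b'\norm{I_{\Xi'}f}{\mu}+C(\Xi')\norm{f}{-1}.
\end{equation}
The derivatives of $\Xi'$ enter only the second constant.

\emph{Rough weights.} Let $W$ be continuous, and continuously differentiable
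along the flow. Put $\norm{W}{X}:=\norm{W}{\infty}+\norm{XW}{\infty}$.
Integration by parts along each geodesic gives
\[
 I(Wf)(z)=W(\varphi_{\tau(z)}z)\,If(z)-I\big((XW)Jf\big)(z),\qquad
 J(Wf)=W\,Jf-J\big((XW)Jf\big).
\]
By (F1), $I$ and $J$ are bounded on $L^2(SM_1)$. Thus~\eqref{eq:flat} yields
\[
 \norm{I(Wf)}{\mu}+\norm{J(Wf)}{L^2}\lesssim\norm{W}{X}\norm{f}{-1/2}.
\]
The equation for $W_\Xi$ and Gronwall's inequality show that $\norm{W_\Xi}{X}$
and $\norm{W_\Xi^{-1}}{\infty}$ are bounded, and that
$\norm{W_\Xi-W_{\Xi'}}{X}\lesssim\norm{\Xi-\Xi'}{\infty}$, with constants
depending only on $b$. This proves~\eqref{eq:upper} and~\eqref{eq:perturb}.

Finally, choose a smooth $\Xi'$, bounded by $b$, with
$C_b'C_b\norm{\Xi-\Xi'}{\infty}\le1/2$. Inserting~\eqref{eq:perturb}
into~\eqref{eq:garding} gives~\eqref{eq:fredholm}, after enlarging $C_b$.
\end{proof}

We record two properties of $J_\Xi$. They are evident for pairs in $L^2(M)$, and
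they extend to pairs in $H_M^{-1/2}$ by~\eqref{eq:upper}. First,
$(X+\Xi)J_\Xi f=f$ over the interior of $M_1$. Second, along almost every
geodesic which meets $M$,
\begin{equation}\label{eq:outside}
 W_\Xi J_\Xi f=0\ \text{ before it enters }M,\qquad
 W_\Xi J_\Xi f=I_\Xi f\ \text{ after it leaves }M.
\end{equation}
Along almost every other geodesic both $J_\Xi f$ and $I_\Xi f$ vanish.

We also note that $X+\Xi$ raises modes by at most one, so that
$(X+\Xi)(u-Qu)$ never has positive modes. Hence, for $u\in L^2$ supported in
$SM$,
\begin{equation}\label{eq:project}
 (X+\Xi)u\text{ has no positive modes}\quad\Longrightarrow\quad Qu\in\K_\Xi .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
Let $u\in\K_\Xi$. Then $f:=(X+\Xi)u$ has only the modes $-1$ and $0$, so it is a
pair in $H_M^{-1}$. We first show that it lies in $H_M^{-1/2}$.

Let $f'$ be a smooth pair supported in a fixed compact neighbourhood of $M$ in
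the interior of $M_1$. Extend $If'$ to a function $w$ which is constant along the
flow. Then $w$ is smooth over the interior and $Xw=0$, so that
$\scalar{Xu}{w}=0$. By (F1) and~\eqref{eq:flat},
\[
 |\scalar{f}{\mathcal N_0f'}|=|\scalar{f}{w}|=|\scalar{\Xi u}{w}|
 \lesssim\norm{u}{L^2}\norm{If'}{\mu}\lesssim\norm{u}{L^2}\norm{f'}{H^{-1/2}}.
\]
Thus $\mathcal N_0f$ is of class $H^{1/2}$ near $M$. Since $\mathcal N_0$ is
elliptic of order $-1$, we get $f\in H_M^{-1/2}$.

Now $u':=u-J_\Xi f$ is in $L^2$ and satisfies $Xu'=-\Xi u'$. Along almost every
geodesic it therefore solves a linear ordinary differential equation, and it
vanishes initially. Hence $u=J_\Xi f$. As $u$ vanishes outside $SM$,
\eqref{eq:outside} gives $I_\Xi f=0$. So $u\mapsto f$ maps $\K_\Xi$ injectively
into the kernel of $I_\Xi$. That kernel is finite dimensional
by~\eqref{eq:fredholm}, because the embedding $H_M^{-1/2}\subset H_M^{-1}$ is
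compact.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:eigen}]
We first construct holomorphic first integrals of modulus close to one.
Parametrize $\partial M_2$ by $\mathbb R/2\pi\mathbb Z$. For $(x,v)\in SM_1$ let
$\phi(x,v)$ be the parameter of the point where the geodesic leaves $M_2$. Then
$\phi$ is smooth and $X\phi=0$. Since $M_2$ has no conjugate points, $V\phi$ does
not vanish, and we orient $\partial M_2$ so that $V\phi\ge c>0$ on $SM_1$.

Put $E_\ell:=e^{i\ell\phi}$ for $\ell\in\mathbb N$. For $j\ge1$, its Fourier
coefficient of index $-j$ is
\[
 \frac1{2\pi}\int_0^{2\pi}e^{i(\ell\phi(x,\theta)+j\theta)}\,d\theta .
\]
The phase has $\theta$-derivative at least $c\ell+j$, and its higher derivatives
are $O(\ell)$. By repeated integration by parts, this coefficient and each of its
$x$-derivatives is $O((\ell+j)^{-N})$ for every $N$. Therefore
$E_\ell-QE_\ell\to0$ in $C^\infty(SM_1)$. Since $XE_\ell=0$, we have
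\[
 XQE_\ell=-X(E_\ell-QE_\ell).
\]
The left side has no modes below $-1$, and the right side has none above $0$. So
this function has only the modes $-1$ and $0$, and it tends to zero in
$C^\infty$.

By (F3), $X$ maps the Fr\'echet space of smooth holomorphic $w$ for which $Xw$
has only the modes $-1,0$ onto the space of smooth functions with these modes. By
the open mapping theorem there are holomorphic $w_\ell\to0$ in $C^\infty(SM_1)$
with $Xw_\ell=XQE_\ell$. The functions $q_\ell:=QE_\ell-w_\ell$ are then smooth
and holomorphic, and they satisfy
\[
 Xq_\ell=0,\qquad \norm{q_\ell-E_\ell}{\infty}\to0 .
\]

For $u\in\K_\Xi$ the distribution $(X+\Xi)(\bar q_\ell u)=\bar q_\ell(X+\Xi)u$
has no positive modes. By~\eqref{eq:project}, $T_\ell u:=Q(\bar q_\ell u)$
defines a linear map of $\K_\Xi$ into itself. For $u,u'\in\K_\Xi$ we have
\[
 \scalar{T_\ell u}{u'}=\scalar{\bar q_\ell u}{u'}
 =\scalar{e^{-i\ell\phi}u}{u'}+o(1)\longrightarrow0,
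\]
by the Riemann--Lebesgue lemma, which applies because $V\phi>0$. Since $\K_\Xi$
is finite dimensional, $T_\ell\to0$ in norm.

Fix $\ell$ with $\|T_\ell\|\le1/4$ and $|q_\ell|\ge1/2$. If $\K_\Xi\neq\{0\}$,
then $T_\ell$ has an eigenvector $u$, with an eigenvalue $\bar\rho$ of modulus at
most $1/4$. The function $p:=q_\ell-\rho$ is holomorphic and has no zeros, and
$Q(\bar pu)=T_\ell u-\bar\rho u=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:carleman}]
We shall use repeatedly that
\begin{equation}\label{eq:toeplitz}
 Q(\bar a\,Qy)=Q(\bar ay)\qquad\text{for smooth holomorphic }a .
\end{equation}

\emph{Step 1: a Bernstein inequality on the fibres.} For $x\in M_1$ let
\[
 \mathcal E_x:=\{y\in L^2(S_xM_1),\ Qy=y,\ Q(\bar py)=0\},\qquad
 B_x:=Q\,\bar p^{-1}(\Id-Q)\,\bar p .
\]
The operator $B_x$ is the identity on $\mathcal E_x$. By~\eqref{eq:toeplitz} its
range lies in $\mathcal E_x$, so it is a projection onto that space. In the
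Fourier basis, the entries of $Q\bar p^{-1}(\Id-Q)$ are the Fourier coefficients
of $1/\bar p$ of index $j+l$, with $j\ge0$ and $l\ge1$. These decay faster than
any power, together with their $x$-derivatives. Hence $B_x$ has an integral
kernel which is smooth in $(x,\theta,\theta')$.

This has two consequences. The spaces $\mathcal E_x$ form a smooth vector bundle
of finite rank, with local frames consisting of smooth functions of $(x,\theta)$.
Moreover, there is a constant $C_p$, depending only on $p$, such that
\begin{equation}\label{eq:fibre-bernstein}
 \sum_{j\ge0}(j+1)^2\norm{y_j}{L^2}^2\le C_p\norm{y}{L^2}^2
\end{equation}
for all $y\in L^2(SM_1,\C^r)$ with $Qy=y$ and $Q(\bar py)=0$.

\emph{Step 2: regularity.} In a local frame, each component of $u$ is a finite
sum $\sum_lc_l(x)\psi_l(x,\theta)$ with smooth $\psi_l$ and with $c_l\in L^2$.
Let $Q'$ be the projection onto the positive modes. Then
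$\mathcal Dc:=Q'X\sum_lc_l\psi_l$ is a first order differential operator in $x$,
with smooth coefficients and values in $L^2(S^1)$. We have
$\mathcal Dc\in L^2$, because $Q'Xu=-Q'\Xi u$.

The principal symbol of $\mathcal D$ at $\zeta\ne0$ sends
$\psi\in\mathcal E_x$ to $iQ'(\zeta(v)\psi)$. If this is zero, then
$\zeta(v)\psi=d_0+d_1e^{-i\theta}$ with constants $d_0,d_1$. The left side
vanishes at two opposite directions, so $d_0=d_1=0$ and $\psi=0$. The symbol is
thus injective, and $\mathcal D^*\mathcal D$ is an elliptic system of second
order. From $\mathcal D^*\mathcal Dc\in H^{-1}_{\rm loc}$ we infer that
$c\in H^1_{\rm loc}$.

\emph{Step 3: twisting.} Since $M_1$ is a disc, by (F2) there is a real one-form
$A$ with $i(\eta_+A_{-1}-\eta_-A_1)=1$. By (F3) there is a holomorphic $w$ with
$Xw=iA$. For $s>0$ put
\[
 y:=Q(e^{s\bar w}u).
\]
From~\eqref{eq:toeplitz} we get $u=Q(e^{-s\bar w}y)$ and
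$Q(\bar py)=Q(e^{s\bar w}Q(\bar pu))=0$. So~\eqref{eq:fibre-bernstein} holds for
$y$, with a constant that does not depend on $s$. Next,
\[
 (X+isA+\Xi)(e^{s\bar w}u)=e^{s\bar w}(X+\Xi)u
\]
has no positive modes. Since $X+isA+\Xi$ raises modes by at most one, neither has
$(X+isA+\Xi)y$. With $\eta^s_\pm:=\eta_\pm+isA_{\pm1}$ this says that
\begin{equation}\label{eq:recurrence}
 \eta_+^sy_{j-1}+\eta_-^sy_{j+1}+\Xi y_j=0,\qquad j\ge1 .
\end{equation}

\emph{Step 4: the energy estimate.} Let $a_j:=\norm{\eta_-^sy_j}{L^2}$ and
$b_j:=\norm{y_j}{L^2}$. The function $y$ is supported in $SM$. By Step 2 it is
locally a finite sum of $H^1$ functions of $x$ times smooth functions of
$(x,\theta)$. Hence $a_j$ and $b_j$ are finite and decay faster than any power.

By (F2) we have $(\eta_+^s)^*=-\eta_-^s$ and
$[\eta_+^s,\eta_-^s]=\frac i2\kappa V+s$. Therefore
\[
 \norm{\eta_+^sy_{j-1}}{L^2}^2\ge a_{j-1}^2+(s-j\norm{\kappa}{\infty})b_{j-1}^2 .
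\]
On the other hand, \eqref{eq:recurrence} gives
\[
 \norm{\eta_+^sy_{j-1}}{L^2}^2\le\big(a_{j+1}+\norm{\Xi}{\infty}b_j\big)^2
 \le\frac{j+2}{j}\,a_{j+1}^2+\frac{j+2}{2}\norm{\Xi}{\infty}^2b_j^2 .
\]
We combine the two bounds, multiply by $j$, and sum over $j\ge1$. Each term
$(j+2)a_{j+1}^2$ on the right also occurs on the left. What remains, together
with~\eqref{eq:fibre-bernstein}, yields
\[
 s\norm{y}{L^2}^2\le\big(\norm{\kappa}{\infty}+\norm{\Xi}{\infty}^2\big)
 \sum_{j\ge0}(j+1)^2b_j^2
 \le C_p\big(\norm{\kappa}{\infty}+\norm{\Xi}{\infty}^2\big)\norm{y}{L^2}^2 .
\]
For large $s$ this forces $y=0$, and hence $u=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:injective}]
By the three lemmas, $\K_\Xi=\K_{\bar\Xi}=\{0\}$. Let $u:=J_\Xi h$. It solves
$(X+\Xi)u=h$, and it is supported in $SM$ by~\eqref{eq:outside}. Since $h$ has
only the mode zero, \eqref{eq:project} gives $Qu=0$. The complex conjugate
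equation gives $Q\bar u=0$. Thus $u=0$, and so $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
For continuous $\Xi$ let
\[
 c(\Xi):=\inf\{\norm{I_\Xi h}{\mu},\ h\in H_M^{-1/2},\ \norm{h}{-1/2}=1\}.
\]
We claim that $c(\Xi)>0$. Otherwise there are unit vectors $h_l$ with
$I_\Xi h_l\to0$. A subsequence converges in $H^{-1}_M$, and then
by~\eqref{eq:fredholm} also in $H^{-1/2}_M$. Its limit contradicts
Proposition~\ref{prop:injective}. By~\eqref{eq:perturb}, $c(\Xi)$ is continuous
in the supremum norm. Together with~\eqref{eq:upper} this shows that
$\norm{I_\Xi h}{\mu}\asymp\norm{h}{-1/2}$, uniformly on compact sets of fields
$\Xi$.

Extend $\Phi,\Psi\in\mathcal C$ to $M_1$ so that they are constant along the
outer normals. Let $\Xi(x)$ act on $\C^{m\times m}\cong\C^{m^2}$ by
$B\mapsto\Phi(x)B-B\Psi(x)$. The fields $\Xi$ obtained in this way form a compact
set. Suppose that the geodesic starting at $z_1\in\partial_+SM_1$ enters $SM$ at
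$z$. Then $W_\Xi(\varphi_tz)B=W_\Xi(z)\big(U_\Phi(t)BU_\Psi(t)^{-1}\big)$, because
as linear maps of $B$ both sides solve the same initial value problem. Hence
\[
 I_\Xi h(z_1)=W_\Xi(z)\,L_{\Phi,\Psi}h(z).
\]
The map $z_1\mapsto z$ preserves the Santal\'o measures, and $W_\Xi^{\pm1}$ are
uniformly bounded. This proves the first assertion. The second follows
from~\eqref{eq:pseudo}, as $C_\Psi^{\pm1}$ are uniformly bounded.
\end{proof}

\subsection{Proofs of Section~\ref{sec:direct}}

From here on we work on $M$ again. Let $\varrho$ be a smooth boundary defining
function which equals the distance to $\partial M$ near the boundary. Taylor's
formula and (F1) give
$\varrho(\gamma_z(t))\le t\vartheta(z)+Ct^2\lesssim\vartheta(z)^2$. This provides
the constant $c_0$.

\begin{proof}[Proof of Lemma~\ref{lem:boundary}]
Let $h=\Phi-\Psi$. On the set $\{2^{-i-1}<\vartheta\le2^{-i}\}$ we have
$L_{\Phi,\Psi}h=L_{\Phi,\Psi}(\chi_ih)$ and $\lambda\le2^{i+1}\mu$. On
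$\{\vartheta>2^{-i_0}\}$ we have $\lambda\le2^{i_0}\mu$. Summing over these sets
and using Theorem~\ref{thm:link} gives
$\norm{L_{\Phi,\Psi}h}{\lambda}\lesssim\norm{h}{*}$. The Cauchy--Schwarz
inequality and $\tau\lesssim\vartheta$ also give
\[
 |L_{\Phi,\Psi}h(z)|^2\lesssim\vartheta(z)\int_0^{\tau(z)}|h(\gamma_z(t))|^2dt,
\]
so that $\norm{L_{\Phi,\Psi}h}{\lambda}\lesssim\norm{h}{0}$ by (F1). The first
assertion now follows from~\eqref{eq:pseudo}.

The $i$-th collar has width of order $4^{-i}$, so the trace inequality gives
$\norm{\chi_i\psi}{0}\lesssim2^{-i}\norm{\psi}{1}$. By duality,
$\norm{\chi_ih}{-1}\lesssim2^{-i}\norm{\chi_ih}{0}$. With the interpolation
inequality $\norm{\cdot}{-1/2}^2\lesssim\norm{\cdot}{0}\norm{\cdot}{-1}$ we get
\begin{equation}\label{eq:thin}
 2^i\norm{\chi_ih}{-1/2}^2\lesssim\norm{\chi_ih}{0}^2
 \lesssim4^{-i}\min\{\norm{h}{1}^2,\norm{h}{\infty}^2\}.
\end{equation}
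In particular $\norm{h}{*}\lesssim\norm{h}{\infty}$.

Fix $j\in\mathbb N$. For each $i\ge i_0$ with $2^i\le j$, divide the $i$-th
collar into rectangles in boundary normal coordinates, with sides at most
$r_i:=(2^ij)^{-1/2}$. The total number of rectangles needed is at most a multiple
of
\[
 \sum_{2^i\le j}\big(r_i^{-1}+4^{-i}r_i^{-2}\big)
 =\sum_{2^i\le j}\big(2^{i/2}j^{1/2}+2^{-i}j\big)\lesssim j .
\]
Suppose that $P_jh=0$ and that $h$ has mean zero on every rectangle. These are
$O(j)$ linear conditions. Poincar\'e's inequality on the rectangles gives
$\norm{\chi_ih}{0}\lesssim r_i\norm{h}{1}$. Applied to a test function, it gives
$\norm{\chi_ih}{-1}\lesssim r_i\norm{\chi_ih}{0}$. Hence
\[
 2^i\norm{\chi_ih}{-1/2}^2\lesssim2^ir_i^3\norm{h}{1}^2
 =2^{-i/2}j^{-3/2}\norm{h}{1}^2,\qquad 2^i\le j.
\]
By~\eqref{eq:thin}, the terms with $2^i>j$ add up to $O(j^{-2})\norm{h}{1}^2$.
With~\eqref{eq:JB} we obtain
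\[
 \norm{h}{*}\lesssim j^{-3/4}\norm{h}{1}\lesssim j^{-\beta/2-1/4}\norm{h}{\beta}.
\]
This holds on a subspace of codimension $O(j)$, and the min--max principle
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:direct}]
We write $k=k_n$, $K=K_n$ and $\Pi=\Pi_n$. All constants are uniform over
$\Phi_0\in\Sb$. The prior is a Gaussian measure on $C(M,\g)$ whose
Cameron--Martin space is $X_K$, with norm $\sqrt k\norm{\cdot}{\beta}$. The
Gaussian inequalities used below can be found in~\cite[Ch.~2]{GN}.

\emph{Step 1: small balls.} Consider the symmetric convex set
\[
 \mathcal U:=\{h,\ \norm{h}{*}\le D\delta_n,\ \norm{h}{C^\alpha}\le D,\
 \norm{h-P_kh}{0}\le D\veps_n\}.
\]
We claim that $\Pi(\mathcal U)\ge e^{-C_1k}$ for suitable constants $D$ and
$C_1$.

By Lemma~\ref{lem:boundary}, under the prior $\delta_n^{-2}\norm{\Phi}{*}^2$ is
stochastically dominated by a multiple of
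\[
 \frac1k\sum_{j\ge1}(k/j)^{\beta+1/2}g_j^2 .
\]
The part with $j>k$ has bounded expectation, so it is bounded by a constant with
probability at least $1/2$. The part with $j\le k$ is at most one if
$|g_j|\le(j/k)^{\beta/2+1/4}$ for all $j\le k$. This event has probability at
least $0.4^k(k!/k^k)^{\beta/2+1/4}$, and $k!/k^k\ge e^{-k}$. By independence, the
first condition in $\mathcal U$ holds with probability at least $e^{-Ck}$ for all
large $D$, where $C$ does not depend on $D$.

Choose $\alpha<\alpha'<\min\{1,\beta-1\}$. The embedding
$H^\beta\subset C^{\alpha'}$ shows that $\E|\Phi(x)|^2\lesssim1/k$ and
$\E|\Phi(x)-\Phi(x')|^2\lesssim\operatorname{dist}(x,x')^{2\alpha'}/k$. By the
Kolmogorov--Chentsov theorem, $\E\norm{\Phi}{C^\alpha}\lesssim k^{-1/2}$. Since
$\beta>1$, we also have
$\E\norm{\Phi-P_k\Phi}{0}^2\lesssim k^{-1}\sum_{j>k}j^{-\beta}\lesssim\veps_n^2$.
On the Cameron--Martin unit ball these two seminorms are $O(k^{-1/2})$ and
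$O(\veps_nk^{-1/2})$, respectively. By Gaussian concentration, each of the last
two conditions in $\mathcal U$ fails with probability at most $e^{-cD^2k}$ for
large $D$. Taking $D$ large proves the claim.

The Cameron--Martin inequality for symmetric sets now gives
\begin{equation}\label{eq:shift}
 \Pi(h+\mathcal U)\ge\exp\big(-k\norm{h}{\beta}^2/2-C_1k\big),\qquad h\in X_K .
\end{equation}

\emph{Step 2: the normalizing constant.} We have
$\norm{C_{P_K\Phi_0}-C_{\Phi_0}}{\nu}\lesssim\delta_n$. Indeed, if
$\nu\lesssim\mu$, then Theorem~\ref{thm:link} and~\eqref{eq:JB} give the bound
$K^{-\beta/2-1/4}$. In general, Lemma~\ref{lem:boundary} and~\eqref{eq:JB} give
$K^{-\beta/2}$. In both cases Assumption~\ref{ass:trunc} applies.

The set $\mathcal B:=P_K\Phi_0+\mathcal U$ is bounded in $C^\alpha$, uniformly in
$n$. By Lemma~\ref{lem:boundary} we therefore have
$\norm{C_\Phi-C_{\Phi_0}}{\nu}\lesssim\delta_n$ on $\mathcal B$. Let $p_\Phi$ be
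the density of one observation, and let
\[
 \mathcal Z:=\int\prod_{i\le n}\frac{p_\Phi}{p_{\Phi_0}}(Z_i,Y_i)\,d\Pi(\Phi).
\]
We restrict the integral to $\mathcal B$ and use Jensen's inequality. This gives
\[
 \E_0\mathcal Z^{-1}\le\Pi(\mathcal B)^{-1}\sup_{\Phi\in\mathcal B}
 \Big(\int e^{|C_\Phi-C_{\Phi_0}|^2}d\nu\Big)^n
 \le\Pi(\mathcal B)^{-1}(1+C\delta_n^2)^n\le e^{C_2k},
\]
where we used~\eqref{eq:shift} and the uniform boundedness of $C_\Phi$ on
$\mathcal B$. The event $\Omega:=\{\mathcal Z\ge e^{-(C_2+1)k}\}$ thus has
probability at least $1-e^{-k}$.

\emph{Step 3: the sieve.} Let
$\mathcal V:=\{h\in X_K,\ \norm{h}{\beta}\le L'\}$ and
$S':=\mathcal V+\mathcal U$. By Step 1 and Borell's isoperimetric inequality we
can fix $L'$ so that $\Pi(S')\ge1-e^{-(2C_2+4)k}$. By~\eqref{eq:JB} and the
Sobolev embedding, $S'\subset S(k,L)$ for all large $L$.

Take a maximal family of points $h_l\in\mathcal V$ for which the sets
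$h_l+\mathcal U$ are disjoint. By~\eqref{eq:shift} it has at most
$\exp((L'^2/2+C_1)k)$ members. By maximality, the sets $h_l+3\mathcal U$ cover
$S'$.

\emph{Step 4: tests.} The squared Hellinger distance of $p_\Phi$ and $p_\Psi$
equals
\[
 2\int\big(1-e^{-|C_\Phi-C_\Psi|^2/8}\big)\,d\nu .
\]
On uniformly bounded sets of fields it is equivalent to
$\norm{C_\Phi-C_\Psi}{\nu}^2$. By Lemma~\ref{lem:boundary}, each set
$h_l+3\mathcal U$ has Hellinger diameter at most $C_3\delta_n$. A point of this
set with $\norm{C_\Phi-C_{\Phi_0}}{\nu}>L\delta_n$ has Hellinger distance at
least $c_3L\delta_n$ from the truth. The constants $C_3$ and $c_3$ do not depend
on $L$.

If a density has Hellinger distance at least $\epsilon$ from $p_{\Phi_0}$, then
$p_{\Phi_0}$ can be tested against the ball of radius $\epsilon/2$ around it with
both errors at most $2e^{-cn\epsilon^2}$, for a universal $c>0$,
see~\cite[App.~D]{GV}. We take one such test for each set $h_l+3\mathcal U$ which
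contains a point as above, and we let $T\in\{0,1\}$ be their maximum. Since
$n\delta_n^2\asymp k$, for large $L$ we obtain
\[
 \E_0T\le e^{-k},\qquad
 \int_{\mathcal A_n^c}\E_\Phi(1-T)\,d\Pi(\Phi)\le2e^{-(2C_2+4)k}.
\]
The second bound includes the prior mass outside $S'$. The fourth prior moment of
$\norm{\Phi}{0}$ is bounded. Hence Fubini's theorem and the Cauchy--Schwarz
inequality give
\[
 \E_0\Big[(1-T)1_\Omega\int_{\mathcal A_n^c}\big(1+\norm{\Phi}{0}^2\big)\,
 d\Pi(\Phi|D_n)\Big]\lesssim e^{(C_2+1)k}e^{-(C_2+2)k}=e^{-k}.
\]
The assertion follows from Markov's inequality.
\end{proof}

\subsection{Proofs of Section~\ref{sec:modulus} and of the main result}

\begin{proof}[Proof of Proposition~\ref{prop:modulus}]
The sets $\Sb$ and $S(k,L)$, $k\in\mathbb N$, lie in one ball of $C^\alpha$, and
this ball is compact in $C(M)$. Let $\Phi\in S(k,L)$ satisfy
$\norm{C_\Phi-C_{\Phi_0}}{\nu}\le\delta$. Since $\mu\lesssim\nu$,
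Theorem~\ref{thm:link} gives $\norm{\Phi-\Phi_0}{-1/2}\lesssim\delta$.
By~\eqref{eq:JB},
\[
 \norm{\Phi-\Phi_0}{0}\le\norm{P_k(\Phi-\Phi_0)}{0}+\norm{\Phi-P_k\Phi}{0}
 +\norm{\Phi_0-P_k\Phi_0}{0}\lesssim k^{1/4}\delta+k^{-\beta/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Identify a closed coordinate square in the interior of $M$ with $[0,1]^2$. Fix
$0\ne E\in\g$, and let $\psi=\partial_1\psi_0$ for a real function
$0\ne\psi_0\in C_c^\infty((0,1)^2)$. With $\ell:=\lceil k_n^{1/2}\rceil$ and a
small constant $\epsilon>0$ we put
\[
 \Phi^b(x):=\epsilon\,\ell^{-\beta}\sum_{j\in\{0,\dots,\ell-1\}^2}
 b_j\,\psi(\ell x-j)\,E,\qquad b\in\{0,1\}^{\ell^2}.
\]
Then $\norm{\Phi^b}{t}\lesssim\epsilon\ell^{t-\beta}$ for $-1\le t\le\beta$. For
integers $t\ge0$ this holds because the supports are disjoint. For $t=-1$ it
follows by integration by parts, and for the other values by interpolation. In
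particular $\Phi^b\in\Sb$ if $\epsilon$ is small.

The Varshamov--Gilbert bound gives a family of at least $2^{\ell^2/8}$ vectors
$b$, including zero, any two of which differ in at least $\ell^2/8$ entries. The
difference $h$ of two of the corresponding fields satisfies
\[
 \norm{h}{0}\gtrsim\epsilon\veps_n,\qquad
 \norm{h}{-1/2}\ge\norm{h}{0}^2/\norm{h}{1/2}\gtrsim\epsilon\delta_n .
\]
By Theorem~\ref{thm:link}, their transforms are separated in $L^2(\nu)$ by a
multiple of $\epsilon\delta_n$.

On the geodesics which meet the square, $\vartheta$ is bounded below, and so
$\nu\lesssim\mu$ there. On all other geodesics $C_{\Phi^b}=\Id$. By
Theorem~\ref{thm:link}, the Kullback--Leibler divergence between the laws of
$D_n$ under $\Phi^b$ and under the zero field is
\[
 \frac n2\norm{C_{\Phi^b}-\Id}{\nu}^2\lesssim n\epsilon^2\ell^{-2\beta-1}
 \lesssim\epsilon^2\ell^2 .
\]
For small $\epsilon$ this is at most $1/16$ times the logarithm of the size of
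the family. Both lower bounds now follow from~\cite[Thm.~2.5]{Tsybakov}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal A_n$ be as in Theorem~\ref{thm:direct}. For $\Phi\in\mathcal A_n$,
Proposition~\ref{prop:modulus} and~\eqref{eq:kn} give
\[
 \norm{\Phi-\Phi_0}{0}\le\omega_{\Phi_0}(S(k_n,L),L\delta_n)
 \lesssim k_n^{-\beta/2}+k_n^{1/4}\delta_n=2\veps_n .
\]
On the event described in Theorem~\ref{thm:direct}, the complement of
$\mathcal A_n$ contributes $O(e^{-k_n/2})=O(\veps_n^2)$ to the posterior
integral. This proves the first assertion.

For the second assertion take $K_n=\infty$, and let $\hat\Phi$ be the
$L^2$-projection of the posterior mean onto the closed convex set $\Sb$. The
projection does not increase the distance to $\Phi_0$, and it makes the loss
bounded. By Jensen's inequality and the first assertion,
\[
 \E_0\norm{\hat\Phi-\Phi_0}{0}^2\lesssim\veps_n^2+e^{-k_n/2}\lesssim\veps_n^2
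\]
uniformly over $\Sb$. Proposition~\ref{prop:lower} gives the matching lower
bound.
\end{proof}

\end{document}
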